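\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\p}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The response function of the Lorentz gas]{Absolute continuity of the response function for every finite horizon periodic Lorentz gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take any planar periodic Lorentz gas with smooth dispersing scatterers and finite horizon, for instance one with round scatterers. Let $\nu_E$ be its steady state in a weak field $E$ with a Gaussian thermostat. For a smooth observable $\Phi$ put
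$$\mathcal R_\Phi(E)=\int\Phi\,d\nu_E.$$
We show that $\mathcal R_\Phi$, and in particular the current, is absolutely continuous on every line, and that
$$\mathcal R_\Phi(E+h)=\mathcal R_\Phi(E)+\nabla\mathcal R_\Phi(E)\cdot h+O(|h|^{1+\alpha})$$
outside a set of fields of Hausdorff dimension smaller than two. In zero field, the diffusion matrix is absolutely continuous along every smooth deformation of the scatterers, and differentiable outside a set of dimension smaller than one. No genericity or transversality is assumed. The main ingredient is a Fourier decay estimate along unstable curves that holds on every table.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the main results}

When each map $f_t$ of a smooth family has a physical measure $\mu_t$, one wants to know whether averages $\int\phi\,d\mu_t$ can be differentiated in $t$. This is the \emph{linear response problem}. Ruelle \cite{ruelle} solved it for smooth uniformly hyperbolic systems.

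Singularities change the answer. For piecewise expanding unimodal maps the averages have modulus of continuity $|h|\log(1/|h|)$ (Keller \cite{keller}), and they are differentiable when the family is tangent to the topological class (Baladi and Smania \cite{bs}). For transversal families, de Lima and Smania \cite{dls} proved a central limit theorem for the Newton quotients. They deduced that, for observables with non-zero variance, the averages are not Lipschitz on any set of positive measure. Interval maps serve as models of deterministic transport \cite{khk}, and it is natural to ask whether this irregularity is present in the basic mechanical model, the periodic Lorentz gas. We show that it is not.

A \emph{table} consists of a lattice in $\R^2$ and finitely many compact convex sets with $C^\infty$ boundaries of positive curvature. Their lattice translates are the \emph{scatterers}. We require that the scatterers be pairwise disjoint and that every line meet the interior of one of them (finite horizon). A particle of unit speed is reflected elastically at the scatterers, and between collisions it obeys
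\begin{equation}\label{motion}
\dot q=v,\qquad \dot v=E-(E\cdot v)v .
\end{equation}
For small $E\in\R^2$ the flow on the torus has a unique SRB measure $\nu_E$, which is in general singular. Put $\mathcal R_\Phi(E)=\int\Phi\,d\nu_E$. The choice $\Phi=v$ gives the current. For $E=0$ the position satisfies a central limit theorem, whose covariance $D$ is the diffusion matrix (see \cite{cm}).

Chernov, Eyink, Lebowitz and Sinai \cite{cels} proved that the current is differentiable at $E=0$. At $E\ne0$, Bonetto, Daems and Lebowitz \cite{bdl} found numerically a very irregular derivative and argued for non-differentiability. Demers and Zhang \cite{dz} obtained H\"older continuity under changes of the field and of the table. Chernov and Dolgopyat \cite[Chapter 5]{cd} obtained a log-Lipschitz bound for a Green--Kubo matrix as a function of the position of a scatterer. Linear response at non-zero field, or else a description of the regularity of the current, is Problem 8.9 in the survey of Demers and Liverani \cite{dl}. See also Canestrari \cite{can} for the response to a small hole.

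\begin{theorem}\label{main}
For every table and every $p\in(2,\infty)$ there are $E_0,\alpha>0$ such that the following holds for every $C^\infty$ function $\Phi$ of the position on the torus and of the velocity.
\begin{itemize}
\item[A.] $\mathcal R_\Phi$ belongs to $W^{1,p}$ of the disc $\{|E|<E_0\}$. At every $E$ outside a set of Hausdorff dimension smaller than $2$,
\begin{equation}\label{exp}
\mathcal R_\Phi(E+h)=\mathcal R_\Phi(E)+\nabla\mathcal R_\Phi(E)\cdot h+O(|h|^{1+\alpha}).
\end{equation}
\item[B.] The restriction of $\mathcal R_\Phi$ to any chord of the disc belongs to $W^{1,p}$. It has an expansion as in \eqref{exp} outside a set of Hausdorff dimension smaller than $1$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{main2}
Let $E=0$ and let the scatterers of a table depend in a $C^\infty$ way on a parameter $t$ in a compact interval. Then $t\mapsto D(t)$ belongs to $W^{1,p}$ for every $p<\infty$. It has an expansion as in \eqref{exp} outside a set of Hausdorff dimension smaller than $1$.
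\end{theorem}

Both theorems apply to round scatterers, with the field or a radius as the parameter. At the non-exceptional parameters the derivative is obtained by differentiating the series \eqref{kawasaki} and \eqref{gk} term by term, and the differentiated series converge exponentially fast. The next statement holds for all absolutely continuous functions. It is the opposite of the conclusion of \cite{dls}.

\begin{cor}
The functions in Theorems \ref{main}.B and \ref{main2} have graphs of finite length. They are Lipschitz on closed sets whose complements have arbitrarily small measure.
\end{cor}

Following \cite{dls}, we split the derivative into a Tame part and a Wild part. For a unimodal map the Wild part is a Birkhoff sum along the single critical orbit. For a billiard it is an integral, over all grazing orbits, of a function of the past times a function of the future. Such two-sided integrals appear in \cite[Section 5.7]{cd}, and their decay is a form of the conditional mixing that Wormell \cite{wormell} related to linear response.

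As $t$ varies, the past and the future slide along the grazing curve at different speeds, so the Wild part is locally a convolution. Its weight is bounded by the relative speed, and for this reason no transversality is needed. To show that the convolution is small we prove Fourier decay for its factors. This comes from the roughness of the stable holonomy, which tangencies force on every table.

Deducing Fourier decay from the non-concentration of a derivative is an idea of Kaufman \cite{kaufman}, developed further in \cite{bd}. Related uses of rough holonomies are due to Dolgopyat \cite{dolg}, Tsujii and Zhang \cite{tz} and Leclerc \cite{leclerc}. Smoothing a convolution through the Fourier decay of one factor is as in Shmerkin \cite{shm}.

\begin{remark}
We do not prove differentiability at every parameter, and we do not know whether the exceptional sets are empty.
\end{remark}

\section{Families of Lorentz gases}

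A \emph{family} is of one of two types, with $t$ in a neighbourhood of a compact interval $\mathcal I$.
\begin{itemize}
\item[(i)] The field is zero and the scatterers depend smoothly on $t$. Here $E_0=0$.
\item[(ii)] The table is fixed and $E(t)$ moves with unit speed on a line, with $|E(t)|\le E_0$ for $t\in\mathcal I$.
\end{itemize}
The constants $C$, $\gamma>0$ and $\theta\in(0,1)$ may change from line to line. Those that enter an exponent depend only on the scatterers, and $E_0$ is chosen after them. In an argument involving at most $n$ collisions we assume that $n$ is large, and we write
$$X\lesssim Y\quad\text{for}\quad |X|\le Cn^Ce^{CE_0n}\,Y.$$
Thus $X\lesssim e^{-\gamma n}$ implies exponential decay once $E_0$ is small. We write $X\asymp Y$ if $X/Y$ is bounded above and below. The number $\sigma$ is always small, and is rounded so that $1/\sigma$ is an integer.

\subsection{Coordinates}
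Identify $\R^2$ with $\mathbb C$. By \eqref{motion}, $\arg v+\operatorname{Im}(\bar Eq)$ is constant between collisions. Hence the conformal map
$$\Theta_E(q)=(e^{\bar Eq}-1)/\bar E,\qquad \Theta_0=\mathrm{id},$$
sends flights to straight segments (compare \cite{woj}). It is close to the identity on bounded sets, and it conjugates the translation by $\kappa$ to a similarity of ratio $e^{E\cdot\kappa}$.

The \emph{chart} of a scatterer is obtained by translating it to a fixed reference copy, applying $\Theta_E$, and dividing by the perimeter $P$ of the image. Any two charts differ by a similarity. Let $r\in\R/\mathbb Z$ be the arclength and $\K$ the curvature of a scatterer in its own chart. Let $\phi\in[-\pi/2,\pi/2]$ be the angle of reflection. The collision space $M$, with coordinates $x=(r,\phi)$, does not depend on $t$. Denote by $F=F_t$ the collision map, and put
$$\mu=\cos\phi\,dr\,d\phi,\qquad \iota(r,\phi)=(r,-\phi).$$
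Then $\iota F\iota=F^{-1}$.

Along an orbit $x_i=(r_i,\phi_i)$ write $c_i=\cos\phi_i$. In the chart of the $i$-th scatterer, let $\tau_i$ be the length of the next flight and $s_i$ the perimeter of the next scatterer. So $s_i=e^{E\cdot\kappa_i}P_{i+1}/P_i$, where $\kappa_i$ is the lattice displacement of the flight. The usual formula for $DF$ \cite[(2.26)]{cm} becomes
\begin{equation}\label{DF}
\K_0\,dr_0+d\phi_0=\K_1\,dr_1-d\phi_1=-\frac{c_0\,dr_0+s_0c_1\,dr_1}{\tau_0}.
\end{equation}
The Jacobian of $F^k$ with respect to $\mu$ is therefore $w_k=(s_0\cdots s_{k-1})^{-1}$. At fixed $t$ it depends only on the itinerary, and $|\log(w_k/w_i)|\le C+CE_0|k-i|$.

A \emph{flight observable} is a translation invariant function of a flight which, for each pair of scatterers, is a smooth function of $(r_0,r_1,t)$. Examples are $\kappa_0$, $w_1$, and the integral of a smooth $\Phi$ over the flight.

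\subsection{Fronts}
A \emph{front} is a graph $\phi=\varphi(r)$ over an interval $I$, with $\varphi'\ge0$ and $\|\varphi\|_{C^5}\le C$. It is \emph{unstable} if $\varphi'\ge\K$. We parametrize it by $y=r_0\in I$, and $|\cdot|$ denotes Lebesgue measure.

The map $F$ cuts a front into boundedly many pieces. The smooth components of the $i$-th image are graphs of functions $\varphi_i$. Put
$$\lambda_i=|\partial_yr_i|,\qquad b_i=\K_i+\varphi_i',\qquad \beta_i=(c_i+\tau_ib_i)/s_i .$$
By \eqref{DF}, $\partial_yr_i$ has sign $(-1)^i$, and
\begin{equation}\label{rec}
c_{i+1}\lambda_{i+1}=\beta_i\lambda_i,\qquad b_{i+1}=2\K_{i+1}+c_{i+1}b_i/\beta_i .
\end{equation}
So $b_i\asymp\beta_i\asymp1$. Lemma \ref{cont} will bound the $C^5$ norms of the $\varphi_i$ uniformly, so all images are unstable fronts. Since $\beta_i/c_i\ge(1+\tau_i\K_i)/s_i$, there is $\Lambda>1$ such that
\begin{equation}\label{expand}
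\lambda_k/\lambda_i\ge C^{-1}\Lambda^{k-i}\max\{w_k/w_i,\,w_i/w_k\}\qquad(i\le k).
\end{equation}
Since $F^k$ has at most $C^k$ components on a front, each with image of bounded length,
\begin{equation}\label{count}
\int_I\lambda_k\,dy\le C^k .
\end{equation}

For $k\ge1$ let $\p_k$ be the partition of $I$ into \emph{cylinders}. These are the maximal intervals on which $F^k$ is smooth and each $x_i$, $1\le i\le k$, stays in one homogeneity strip. (The $h$-th strip has $\cos\phi\asymp h^{-2}$ and width $\asymp h^{-3}$.) On $\omega\in\p_k$ put $\Psi_k=1/|r_k(\omega)|$. The next lemma contains all the statistical theory of billiards that we use.

\begin{lemma}\label{known}
The following holds uniformly in $t$ and in the front.
\begin{itemize}
\item[A.] On each cylinder of $\p_k$ the functions $c_i,\lambda_i$, $1\le i\le k$, are constant up to a factor $C$, and $\Psi_k\ge C^{-1}c_k^{-3/2}$.
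\item[B.] $\Ex(\Psi_{k+n}\mid\p_k)\le C(\theta^n\Psi_k+1)$. The set of $y$ for which $r_k(y)$ is within $\eps$ of an end of the image of its cylinder has measure at most $C\eps^{2/3}$.
\item[C.] Let $\mu_t$ be the SRB measure of $F_t$, and let $B$ be a flight observable or a Lipschitz function on $M$. Then
$$\Big|\int_I\big(B\circ F^n-\mu_t(B)\big)\,dy\Big|\le C\|B\|\theta^n,$$
where $\|B\|$ is the $C^1$ norm in $(r_0,r_1)$ or the Lipschitz norm.
\end{itemize}
\end{lemma}
\begin{proof}
For a homogeneous unstable curve $W$ these are the distortion bound, the growth lemma and the equidistribution theorem. See \cite[Chapter 5, Theorems 5.52 and 7.31]{cm} for $E=0$, \cite{ch1,ch2} for weak fields, and \cite[Section 2]{dz} for uniformity under deformations. In that setting the measure in B is $O(\eps)$, and the integral in C is $O(\|B\|\min\{|W|,|W|^{-C}\theta^n\})$.

The first image of a front consists of boundedly many unstable curves of bounded curvature, with a density $c_1/\beta_0$ of bounded variation. Cut them along the strips, and sum the above bounds over the resulting curves of length $O(h^{-3})$. This gives the stated form.
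\end{proof}

Subintervals of fronts are fronts. So, integrating by parts, we may insert in C any weight of bounded variation. A flight observable $A$ has bounded variation on the fronts $\phi=\mathrm{const}$, and hence
\begin{equation}\label{decay}
\Big|\int A\cdot B\circ F^n\,d\mu-\mu_t(B)\int A\,d\mu\Big|\le C\|B\|\theta^n .
\end{equation}
By A and B,
\begin{equation}\label{small}
|\{\Psi_k>X\}|\le CX^{-2/3},\qquad |\{c_k<\sigma\}|\le C\sigma\qquad(k\ge1).
\end{equation}

\begin{definition}
A point is \emph{$\sigma$-clear} up to time $k$ if $c_i\ge\sigma$ for $1\le i\le k$, and each of its first $k$ flights stays at distance at least $\sigma$ from all scatterers other than the two it joins. It is \emph{$\sigma$-typical} if in addition
$$\prod_{l=i+1}^{i+p}c_l^{-1}\le(e^p/\sigma)^{C_0}\qquad(0\le i<i+p\le k).$$
\end{definition}

\begin{lemma}\label{typ}
For suitable $C_0$ and $C_1$ the following holds.
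\begin{itemize}
\item[A.] On a front, the points that are not $\sigma$-typical up to time $k$ have measure at most $Ck\sigma^{1/3}$.
\item[B.] Let $x$ be $\sigma$-typical up to time $p$, and let $\eps'=\eps(e^p/\sigma)^{C_1}\le\sigma^2$. If $(x,t)$ is changed by at most $\eps$, then the first $p$ collisions keep their itinerary and move by at most $\eps'$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that the flight from $x_i$ passes within $\sigma$ of another scatterer. Along the front through $x_i$ this distance changes at a rate $\asymp1$. So $x_i$ is within $C\sigma$ of an end of a component on which $F$ is smooth. Then $x_{i+1}$ is within $C\sqrt\sigma$ of an end of the image. By Lemma \ref{known}.B this happens on a set of measure $O(\sigma^{1/3})$. Small values of $c_i$ are controlled by \eqref{small}.

By \eqref{rec} the product in the definition is at most $C^p\lambda_{i+p}/\lambda_i$. By \eqref{count} its mean on a cylinder of $\p_i$ is at most $C^p\Psi_i$. Put $X=e^p/\sigma$ and discard the set $\{\Psi_i>X^3\}$. By Markov's inequality the product is at most $C^pX^5$ outside a set of measure $O(X^{-2})$. Summing over $i$ and $p$ gives A.

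Part B follows by induction from $\|D_{(x,t)}F\|\le C/c_1$.
\end{proof}

\section{Controlling how the orbits move}

A \emph{formal orbit} is a sequence of points on scatterers that satisfies the law of reflection, whether or not other scatterers obstruct the flights. Identity \eqref{DF} holds for formal orbits. Although $F$ is singular, an orbit depends on its two ends in a uniformly smooth way.

\begin{lemma}\label{cont}
Consider an orbit segment with $n$ flights, possibly with tangencies. Prescribe $t$ and $r_n$. At the other end either prescribe $r_0$, or require that $x_0$ lie on a given front (slightly extended if necessary).

For data in a neighbourhood of uniform size there is a unique formal orbit with the same itinerary that is uniformly close to the given one. The derivatives of order at most $5$ of its positions and angles with respect to the data are bounded independently of $n$. The matrix $\MM$ of the linearized equations satisfies
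$$|(\MM^{-1})_{il}|\le C\theta^{|i-l|}.$$
\end{lemma}
\begin{proof}
Each flight determines the angles at both of its ends as smooth functions of its two positions and of $t$. The $i$-th equation says that the two values obtained for $\phi_i$ agree. By \eqref{DF} its linearization is
$$\frac{c_{i-1}}{\tau_{i-1}}dr_{i-1}+\Big(2\K_i+\frac{s_{i-1}c_i}{\tau_{i-1}}+\frac{c_i}{\tau_i}\Big)dr_i+\frac{s_ic_{i+1}}{\tau_i}dr_{i+1}.$$
The condition $\phi_0=\varphi(r_0)$ adds the row $(b_0+c_0/\tau_0)\,dr_0+(s_0c_1/\tau_0)\,dr_1$.

The matrix $\MM$ is tridiagonal with bounded entries. In each column the diagonal entry exceeds the sum of the others by at least $\min\K$. A Neumann series gives the bound on $\MM^{-1}$, and this bound survives small changes of the entries. Now apply the implicit function theorem in the supremum norm. It is uniform in $n$ because each equation involves at most three positions.
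\end{proof}

If the segment is $\sigma$-clear and the data change by less than $\sigma/C$, then the new orbit is a true orbit and is $\sigma/2$-clear, provided that it starts in $M$.

\begin{definition}
A function of $t$ and of a segment with $n$ flights is \emph{local at $i$} if it is bounded and has the following property. Suppose that two segments, with their parameters, have the same itinerary and are $\eps$-close at all times within $p$ of $i$. Then the values differ by at most $C(\eps+\theta^p)$.
\end{definition}

The identity $\MM^{-1}-\tilde\MM^{-1}=\MM^{-1}(\tilde\MM-\MM)\tilde\MM^{-1}$ shows that the entries of $\MM^{-1}$ next to $(i,i)$ are local at $i$. So are the $t$-derivatives of $r_i$ and $\phi_i$ in Lemma \ref{cont}. It also shows that a change of size $\eps$ in the entries of $\MM$ changes each $dr_{i-1}/dr_i$, and hence each $b_i$, by $O(\eps)$.

\begin{lemma}\label{dist}
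Put $\mathcal D_k=\sum_{l=1}^k\lambda_l/c_l$. Along a front, for $q=1,2,3$,
$$|\partial_y^q\log\lambda_k|\le C\mathcal D_k^q,\qquad \mathcal D_k\le C\lambda_k\sum_{l=1}^k\Lambda^{l-k}/c_l .$$
\end{lemma}
\begin{proof}
By \eqref{rec}, $\log\lambda_k=\sum_{l=1}^k(\log\beta_{l-1}-\log c_l)$. By Lemma \ref{cont} the $l$-th term is a function of $r_l$ whose $q$-th derivative is $O(c_l^{-q})$. The first bound follows from the chain rule by induction on $q$, since the bound for smaller orders gives $|\partial_y^qr_l|\le C\lambda_l\mathcal D_l^{q-1}$. The second bound follows from \eqref{expand}.
\end{proof}

Fix a grid of mesh $\ell\le\sigma^2$ in $\R/\mathbb Z$. A \emph{piece of order $k$} is an interval $\omega\subset I$ that contains a point $\sigma$-clear up to time $k$, on which $F^k$ is smooth, and such that $r_k(\omega)$ is a grid interval. Pieces of the same order are disjoint. They cover all $\sigma$-clear points except those within $C\ell$ of the ends of $I$. On a piece, the orbits stay $C\ell$-close up to time $k$, and the inverse $h$ of $r_k$ satisfies
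\begin{equation}\label{piece}
|(\log|h'|)^{(q)}|\le C\sigma^{-q}\quad(q=1,2),\qquad |h'|=\frac{|\omega|}{\ell}\big(1+O(\ell/\sigma)\big).
\end{equation}

\begin{lemma}[Holonomy]\label{hol}
Let $W^z$, $z\in[0,1]$, be fronts over $I$ given by $\varphi+zu$, where $|u|\le C\sigma^4$ and $|u'|\le C\sigma^2$. Let $k\le\sigma^{-1/2}$. Suppose that $y$ is at distance at least $\sigma^3/4$ from the ends of $I$, and that its orbit from $W^0$ has $c_i\ge\sigma/C$ for $0\le i\le k$.

Then there is a formal orbit, starting on $W^z$ at a point $H_k^z(y)$, with the same itinerary and the same $r_k$. At time $i$ it is $O(\theta^i|u(y)|)$-close to the orbit of $y$. Along the path $z\mapsto H_k^z(y)$ the quantities $u$, $c_i$, $\lambda_i$ and $(H_k^z)'$ change by factors $1+O(k\sigma)$. Moreover $\partial_zH_k^z=v_k(H_k^z,z)$, where
\begin{equation}\label{vel}
v_k=-c_0u\sum_{i=0}^{k-1}g_i,\qquad g_i=\frac{w_i}{c_i\lambda_i^2\,(b_i+c_i/\tau_i)} .
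\end{equation}
\end{lemma}
\begin{proof}
Apply Lemma \ref{cont}. We have $\partial_zr_i=-(\MM^{-1})_{i0}\,u(r_0)$ at fixed $r_k$, and the entries of $\MM$ change by $O(\sigma^2)$. So each $\beta_i$ and $c_i$ changes by a factor $1+O(\sigma)$. Also $(H_k^z)'$ is the ratio of the two values of $\lambda_k$.

For \eqref{vel}, regard the $r_i$ as functions of $(y,z)$, so that $v_k=-\partial_zr_k/\partial_yr_k$. At time $i$ the area form $\mu$ takes the value $w_ic_0u$ on $(\partial_y,\partial_z)$. By \eqref{DF} this form equals $-(s_ic_ic_{i+1}/\tau_i)\,dr_i\wedge dr_{i+1}$. Hence
$$\frac{\partial_zr_{i+1}}{\partial_yr_{i+1}}-\frac{\partial_zr_i}{\partial_yr_i}=\frac{\tau_iw_ic_0u}{s_ic_ic_{i+1}\lambda_i\lambda_{i+1}}=c_0u\,g_i .$$
Sum over $i$.
\end{proof}

\section{Decomposition of the derivative}

For flight observables $A$ and $B$ write $B_n=B\circ F^{n-1}$, and consider
$$\Gamma_n(t)=\int A\,B_n\,d\mu .$$
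So $A$ is evaluated on the first of $n$ flights and $B_n$ on the last. Let $Z$ denote differentiation in $t$ with the itinerary, $r_0$ and $r_n$ held fixed.

Write $\mu=\varrho\,dr_0\,dr_n$. By \eqref{DF} and Cramer's rule,
$$\varrho=\frac{c_0}{\det\MM}\prod_{i=0}^{n-1}\frac{s_ic_{i+1}}{\tau_i}.$$
Since $Z\log\det\MM=\sum_i(\MM^{-1}Z\MM)_{ii}$, we obtain
\begin{equation}\label{div}
Z\log\varrho=\sum_{i=0}^n\frac{\psi_i}{c_i},\qquad\text{with $\psi_i$ local at $i$.}
\end{equation}
Note that $\|1/c_i\|_{L^{3/2}(\mu)}\lesssim1$.

Let $\G=\{\phi=\pm\pi/2\}$ be the grazing set. It is a finite union of fronts. If $j,k\ge1$ and $j+k=n+1$, then almost every $y\in\G$ determines a segment of $n$ flights with collisions
$$F^{-j}y,\dots,F^{-1}y,\ Fy,\dots,F^ky.$$
The tangency at $y$ is not counted as a collision. Let $\delta$ be the signed distance from the tangent flight to the scatterer of $y$, measured in the chart of that scatterer. Put
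$$J=\K(y)\,Z\delta .$$
This function is local at the tangency. It plays the role of the transversality functional $J(f_t,v_t)$ of \cite{bs,dls}.

\begin{proposition}\label{formula}
The function $\Gamma_n$ is $C^1$, and
\begin{equation}\label{deriv}
\Gamma_n'=\int\big(Z(AB_n)+AB_n\,Z\log\varrho\big)\,d\mu+\sum_{j+k=n+1}\int_\G J\,w_j(\iota y)\,AB_n\,dy .
\end{equation}
Moreover $\Gamma_n'\lesssim1$ and $|\Gamma_n'(t)-\Gamma_n'(t')|\le Ce^{Cn}|t-t'|^\gamma$.
\end{proposition}
\begin{proof}
Let $\chi$ be a smooth increasing function, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $\delta_{i,O}$ be the distance from the $i$-th flight to a scatterer $O$ that it does not join, measured in the chart of $O$. Put
$$\chi_\eps=\prod_i\chi(c_i/\eps)\prod_{i,O}\chi(\delta_{i,O}/\eps).$$
The function $G=AB_n\chi_\eps$ is smooth in $(x,t)$ and vanishes near all singularities. Therefore
$$\frac{d}{dt}\int G\,d\mu=\int(ZG+G\,Z\log\varrho)\,d\mu .$$
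Let $\eps\to0$. The terms in which $Z$ does not act on $\chi_\eps$ converge to the first integral in \eqref{deriv}. The terms in which $Z$ acts on $\chi(c_i/\eps)$ tend to zero, because $Zc_i$ is bounded and $\mu\{c_i<2\eps\}\lesssim\eps^2$.

In the remaining terms fix $i$, and put $j=i+1$. Use as coordinates the distance $\delta=\delta_{i,O}$ and the point $y\in\G$ of $O$ nearest to the flight. At $x_i$, the measure $\mu$ is the standard measure on lines in the chart of the $i$-th scatterer. In the chart of $O$ the standard measure on lines is $\K\,d\delta\,dy$. Collecting the scale factors, we find that $d\mu(x_0)$ equals $w_j(\iota y)\,\K\,d\delta\,dy$ for almost every $y$ and small $\delta$.

Almost every $y$ has no other tangency, by Lemma \ref{typ}. So these terms converge boundedly to the sum in \eqref{deriv}. By dominated convergence, $\Gamma_n$ is a primitive of the right side of \eqref{deriv}, which is $\lesssim1$.

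For the H\"older bound take $\sigma=|t-t'|^{\gamma'}$ with $\gamma'$ small. We may assume that $\sigma\le e^{-n}$, since otherwise the bound is trivial. Consider the $\sigma$-typical points, with $c_0\ge\sigma$ in the first integral and with typicality in both time directions in the others. By Lemma \ref{typ}.B and locality, the integrands at $t$ and $t'$ differ there by $\lesssim\sigma$. The other points contribute $\lesssim\sigma^{1/9}$, by Lemma \ref{typ}.A and H\"older's inequality.
\end{proof}

Put $\bar B(t)=\mu_t(B)$. Taking $A=1$ in \eqref{decay} and in Proposition \ref{formula}, and choosing $n\asymp\log(1/|t-t'|)$, we get
\begin{equation}\label{holder}
|\bar B(t)-\bar B(t')|\le C|t-t'|^{1/2}.
\end{equation}

From now on assume that
\begin{equation}\label{mean}
\int A\,d\mu=0\qquad\text{for all }t .
\end{equation}
Then the right side of \eqref{deriv} vanishes when $B$ is constant. So we may replace $B_n$ in \eqref{deriv} by $B_n-\bar B(t)$, treating $\bar B(t)$ as a constant under $Z$. After this replacement, call the first integral the \emph{Tame part} $\mathcal T_n$, and the sum $\sum\mathcal W_{j,k}$ the \emph{Wild part}. Define
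$$V_n^+=B_n-\bar B,\qquad V_n^-=w_n\cdot A\circ\iota\circ F^n .$$
Then $V_n^\pm\lesssim1$, and
\begin{equation}\label{cocycle}
V^+_{k+n}=V_n^+\circ F^k,\qquad V^-_{k+n}=w_k\cdot V_n^-\circ F^k .
\end{equation}
For $j,k\ge2$ we have
\begin{equation}\label{W}
\mathcal W_{j,k}=\int_\G J(y)\,V_j^-(\iota y)\,V_k^+(y)\,dy .
\end{equation}
If $j=1$ or $k=1$, the corresponding observable is evaluated on the tangent flight. We then absorb that factor into $J$ and replace $V_1^\pm$ by $1$, so that \eqref{W} still holds.

\begin{lemma}\label{equi}
On every unstable front, $|\int_IV_n^\pm\,dy|\le C\theta^n$.
\end{lemma}

\begin{proposition}\label{tame}
We have $\sup_t|\mathcal T_n|\le Ce^{-\gamma n}$.
\end{proposition}

Both statements are proved in Section \ref{sec_tame}. The next proposition is the heart of the paper. It concerns a single billiard and holds on every table.

\begin{proposition}[Fourier decay]\label{fourier}
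There is $\gamma_1>0$ with the following property. Take an unstable front over $I$ and a real $C^3$ function $h$ on $I$, with $h'\neq0$ and $|(\log|h'|)^{(q)}|\le e^{\gamma_1m}$ for $q=1,2$. Then
$$\Big|\int_IV_m^\pm\,e^{\mathrm ih}\,dy\Big|\le Ce^{-\gamma_1m}.$$
\end{proposition}

No bound on $h'$ is assumed. The proof occupies Sections \ref{sec_nc} and \ref{sec_fourier}. In Section \ref{sec_wild} we deduce the following.

\begin{proposition}\label{wild}
For $j+k=n+1$ we have $\int_{\mathcal I}|\mathcal W_{j,k}|\,dt\le Ce^{-\gamma n}$.
\end{proposition}

\section{Proof of the main theorems}

Under \eqref{mean}, Propositions \ref{tame} and \ref{wild} give $\|\Gamma_n'\|_{L^1(\mathcal I)}\le Ce^{-\gamma n}$. Interpolate with $\Gamma_n'\lesssim1$. If $E_0$ is small in terms of $p$, we get, with a new $\gamma$,
\begin{equation}\label{Lp}
\|\Gamma_n'\|_{L^p(\mathcal I)}\le Ce^{-\gamma n}.
\end{equation}
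Also $|\Gamma_n|\le C\theta^n$ by \eqref{decay}.

For families of type (ii) the constants are the same on all chords. A function whose restrictions to all lines are uniformly $C^{1+\gamma}$ is $C^{1+\gamma}$, by the characterization of this class through second differences. So, on a slightly smaller disc, $\nabla\Gamma_n$ satisfies the H\"older bound of Proposition \ref{formula}. By Fubini's theorem it also satisfies \eqref{Lp}.

\begin{lemma}\label{sum}
Let $\Gamma_n$ be $C^1$ functions on a ball of $\R^d$, and let $p>d$. Suppose that
$$\|\Gamma_n\|_\infty+\|\nabla\Gamma_n\|_{L^p}\le Ce^{-\gamma n},\qquad|\nabla\Gamma_n(t)-\nabla\Gamma_n(t')|\le Ce^{Cn}|t-t'|^\gamma .$$
Then $\sum\Gamma_n\in W^{1,p}$. Outside a set of Hausdorff dimension smaller than $d$, the series $\sum\nabla\Gamma_n$ converges exponentially fast and $\sum\Gamma_n$ has an expansion \eqref{exp} with this gradient.
\end{lemma}
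\begin{proof}
Only the last assertion needs proof. Let $\mathcal N_n$ be the set of centres of balls on which the mean of $|\nabla\Gamma_n|^p$ exceeds $e^{-p\gamma n/2}$. By the H\"older bound we may take these balls of radius at least $e^{-C'n}$, at the cost of a constant factor in the mean.

By Vitali's lemma, $\mathcal N_n$ is covered by balls of radii $\rho_i\ge e^{-C'n}$ with $\sum\rho_i^d\le Ce^{-p\gamma n/2}$. So $\sum\rho_i^{d-\eps}$ decays exponentially in $n$ if $\eps$ is small. Hence $\limsup\mathcal N_n$ has dimension at most $d-\eps$.

At any other interior point, Morrey's inequality gives, for large $n$ and small $h$,
$$|\Gamma_n(t+h)-\Gamma_n(t)|+|h|\,|\nabla\Gamma_n(t)|\le C|h|e^{-\gamma n/2}.$$
Use this for $n>\eps'\log(1/|h|)$, with $\eps'$ small, and use the H\"older bound for the other $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $B$ be a flight observable. We have $\int B\circ F^{n-1}d\mu=\int w_1\,B\circ F^n\,d\mu$. So \eqref{decay} yields the Kawasaki formula
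\begin{equation}\label{kawasaki}
\mu(M)\,\mu_E(B)=\int B\,d\mu+\sum_{n\ge1}\int(1-w_1)\,B\circ F^n\,d\mu .
\end{equation}
The first term is $C^{1+\gamma}$ by Proposition \ref{formula}. The observable $A=1-w_1$ satisfies \eqref{mean}. Thus Lemma \ref{sum} applies to the series, both on the disc and on each chord.

Finally $\mathcal R_\Phi(E)=\mu_E(B_\Phi)/\mu_E(B_1)$, where $B_\Phi$ is the time integral of $\Phi$ over a flight. The denominator is bounded below, so the quotient has the same properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Here $E_0=0$, so \eqref{Lp} holds for every $p$. The measure $\mu_t$ is $P\mu$, normalized. The Green--Kubo formula reads
\begin{equation}\label{gk}
D(t)=\frac1{\bar\tau(t)}\sum_{n\in\mathbb Z}\int\kappa_0\otimes(\kappa_0\circ F^n)\,d\mu_t .
\end{equation}
The mean free path $\bar\tau$ is $\pi$ times the free area divided by the total perimeter, so it is smooth in $t$. The terms with $n<0$ are the transposes of those with $n>0$. By time reversal, the components of $A=P\kappa_0$ satisfy \eqref{mean}. Apply Lemma \ref{sum}.
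\end{proof}

\section{Non-concentration of the Jacobian of the holonomy}\label{sec_nc}

In this section we show that the logarithm of the Jacobian of the holonomy between two distinct fronts is rarely close to a given smooth function. In the setting of Lemma \ref{hol}, let $f_0,f_1$ be functions on $I$ whose first two derivatives are bounded by $\sigma^{-3}$. Put
\begin{equation}\label{Delta}
\begin{split}
\Delta_k&=f_1\circ H_k^1-f_0+\log(H_k^1)'\\
&=f_1\circ H_k^1-f_0+\int_0^1\partial_yv_k(H_k^z,z)\,dz .
\end{split}
\end{equation}

\begin{proposition}\label{nc}
There are $C_*,\gamma>0$ with the following property. Suppose that $N\ge C_*\log(1/\sigma)$, that $3N\le K\le\sigma^{-1/2}$, and that $\sigma\le w_i\le1/\sigma$ for $i\le K$. Let $\EE$ be the set of $y$, at distance at least $\sigma^3/2$ from the ends of $I$, such that
$$\min_{0\le i\le K}c_i\ge\sigma/8,\qquad|u(y)|\ge\sigma^{10},\qquad|\Delta_K(y)|\le e^{-C_*N}.$$
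Then $|\EE|\le Ce^{-\gamma N}$.
\end{proposition}

All cylinders below refer to $W^0$. By \eqref{count}, after removing a set of measure $O(e^{-N})$ we may assume that $\lambda_{2N}\le e^{CN}$ on $\EE$. Put
$$\Lambda_0=\Lambda^{1/10},\qquad\Xi_k=\sum_{i=1}^k\Lambda_0^{i-k}\Psi_i .$$
The function $\Xi_k$ is constant on the cylinders of $\p_k$.

\begin{lemma}\label{ld}
For every $\eps>0$ there are $R$ and $\gamma>0$ such that, outside a set of measure $Ce^{-\gamma N}$, at most $\eps N$ times $k\le5N$ have $\Xi_k>R$.
\end{lemma}
\begin{proof}
By Lemma \ref{known}.B there is $n$ such that $\Ex(\Xi_{k+n}\mid\p_k)\le\Xi_k/4+C$. Hence $X_k=\Xi_k+R$ satisfies
$$\Ex(X_{k+n}\mid\p_k)\le(1+C/R)X_k,$$
and the right side can be multiplied by $5/8$ where $\Xi_k>R$.

Let $Y$ count the times $k\le5N$ with $\Xi_k>R$ in one residue class modulo $n$. Iterating the inequality gives $\Ex((8/5)^Y\mid\p_1)\le C_R(1+C/R)^{5N}\Psi_1$. Take $R$ large, discard $\{\Psi_1>e^{\gamma N}\}$ by \eqref{small}, and apply Markov's inequality in each class.
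\end{proof}

\begin{lemma}\label{graze}
Given $R$, there are $T_0$ and $\eps_0>0$ with the following property. For every small $\eta$, every front of length at least $1/R$ has a time $1\le n\le T_0$ and a subinterval on which $F^n$ is smooth, $c_l\ge\eps_0$ for $1\le l<n$, and $c_n$ runs monotonically through $[\eta,2\eta]$.
\end{lemma}
\begin{proof}
Choose $T_0$ so large that, by \eqref{expand}, $F^{T_0}$ cannot be smooth on the middle half of $I$. Let $I_n$ be obtained from $I$ by removing a length $n|I|/(4T_0)$ at each end. Take the least $n$ such that $F^n$ is not smooth on $I_n$. For $1\le l<n$ the angle $\phi_l$ is monotone on $I_{n-1}$, with derivative bounded below in modulus. So $c_l\ge\eps_0$ on a neighbourhood of $I_n$ of definite size.

At some point of $I_n$ the $n$-th flight is tangent to a scatterer. On one side of this point, say the right, begins a component of smoothness of $F^n$ along which $c_n$ grows from $0$. If $c_n$ reaches $2\eta$ on it, we are done.

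Otherwise the component has length $O(\eta)$. Its right end is a tangency to a nearer scatterer, because $|\phi_n|$ moves monotonically away from $\pi/2$. The rays just beyond this end hit the nearer scatterer, so $c_n$ again grows from $0$ on the next component. There are boundedly many components. Hence the process stops within distance $O(\eta)$ of $I_n$.
\end{proof}

Use Lemma \ref{ld} with $\eps=1/2$ to fix $R$. For $N\le k\le2N$, call $\omega\in\p_k$ \emph{good} if it meets $\EE$ and $\Xi_k\le R$ on it. Given $n$ and $\eps$, consider the condition
\begin{equation}\label{star}
c_l\ge\eps\Lambda_0^{-2(l-n)}\qquad\text{for }n<l\le K .
\end{equation}
Let $C_2$ be the constant of Lemma \ref{known}.A.

\begin{lemma}\label{hole}
There is $p_0>0$ such that for every good $\omega\in\p_k$ there are an interval $\omega'\subset\omega$ with $|\omega'|\ge4p_0|\omega|$, a time $n\in[k,k+T_0]$ and a number $\eps\in(0,1)$ with the following properties.
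\begin{itemize}
\item[A.] Condition \eqref{star}, with $C_2\eps$ in place of $\eps$, holds on at least half of $\omega'$.
\item[B.] Condition \eqref{star} fails at every point of $\EE\cap\omega'$.
\end{itemize}
\end{lemma}
\begin{proof}
Constants in this proof may depend on $R$. On $\omega$ we have $|\omega|\asymp1/\lambda_k$ and $1/c_l\le C\Lambda_0^{k-l}$ for $1\le l\le k$. By Lemma \ref{known}.A, $\Delta_k$ is defined on all of $\omega$.

If $C_*$ is large, then $|\omega|\le\sigma^{20}$. So $U=c_0u$ has constant sign, and constant size up to a bounded factor, along all the holonomy paths that start in $\omega$. Put $\dd=|U|w_k/\lambda_k$, evaluated at some point of $\omega$. Then $\dd\ge\sigma^{13}/\lambda_k$. For $C_*$ large this gives
\begin{equation}\label{dlarge}
\dd\ge e^{-C_*N}+\sigma^{-C}\lambda_k^{-2},
\end{equation}
where $C$ is the absolute exponent in the error terms below.

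\smallskip\noindent\emph{Step 1: bounds on $g_i$.}
For $i\ge1$ we have $g_i\asymp w_i/(\lambda_{i-1}\lambda_i)$. The quantities $c_i$ and $b_i$ are uniformly smooth functions of $r_i$, and $\tau_i$ is a uniformly smooth function of $r_{i+1}$. By Lemma \ref{dist},
$$|\partial_y^qg_i|\le Cg_i\mathcal D_{i+1}^q\quad(q\le3),\qquad|\partial_yg_i|\le Cg_i(\mathcal D_i+\lambda_{i+1}).$$
In particular the derivatives of $v_k$ of order at most $2$ are $O(\sigma^{-C})$, and
\begin{equation}\label{gprime}
|\partial_yg_i|\le C\,\frac{w_i}{\lambda_{i-1}}\sum_{l=1}^{i+1}\frac{\Lambda^{l-i}}{c_l}.
\end{equation}

\smallskip\noindent\emph{Step 2: $\Delta_k$ is almost affine on $\omega$.}
The bound on $\partial_y^2v_k$ gives $(H_k^z)''=O(\sigma^{-C})$. Differentiating \eqref{Delta} twice, we get
$$\Delta_k''=-\int_0^1U\sum_{i=1}^{k-1}\partial_y^3g_i\cdot\big((H_k^z)'\big)^2dz+O(\sigma^{-C}).$$
For $1\le i<k$ we have $\mathcal D_{i+1}\le C\lambda_i\Lambda_0^{2(k-i)}$ and $g_i\le Cw_i\lambda_i^{-2}\Lambda_0^{k-i}$. So \eqref{expand} gives
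$$|\partial_y^3g_i|\le Cw_k\lambda_k(\Lambda_0^7/\Lambda)^{k-i}.$$
Hence $|\Delta_k''|\le C\dd\lambda_k^2$. Thus $\Delta_k$ is within $C\dd$ of an affine function on $\omega$.

\smallskip\noindent\emph{Step 3: the later collisions must cancel $\Delta_k$ on $\EE$.}
Let $y\in\EE\cap\omega$. Along the path $H_K^z(y)$ the coordinate $r_k$ moves with speed $\lambda_k|v_K-v_k|=O(\sigma^{-C}\lambda_k^{-1})$. Therefore
$$|H_K^z(y)-H_k^z(y)|\le\sigma^{-C}\lambda_k^{-2}.$$
Replacing one path by the other in \eqref{Delta} costs $O(\sigma^{-C}\lambda_k^{-2})$. The term $\partial_yU\sum_{i\ge k}g_i$ is of the same order. By \eqref{dlarge} and the definition of $\EE$,
\begin{equation}\label{cancel}
|\Delta_k(y)-\Sigma(y)|\le\dd,\qquad\Sigma(y)=\int_0^1\Big(U\sum_{i=k}^{K-1}\partial_yg_i\Big)(H_K^z(y),z)\,dz .
\end{equation}
By Lemma \ref{hol}, $c_i$ and $\lambda_i$ are constant up to a factor $2$ along the path.

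\smallskip\noindent\emph{Step 4: the case in which $\Delta_k$ is large.}
Take $n=k$. Apply \eqref{small} to the front $F^k\omega$, whose length is at least $1/R$. We find $\eps$ such that \eqref{star} holds with $C_2\eps$ on $7/8$ of $\omega$. Where \eqref{star} holds, \eqref{gprime} and \eqref{expand} give $|\Sigma|\le C\dd/\eps$.

Fix $R_1$ much larger than $C/\eps$, and suppose that $\sup_\omega|\Delta_k|>R_1\dd$. By Step 2, $|\Delta_k|\ge R_1\dd/4$ on an interval $\omega'$ of length $|\omega|/4$. Property A is clear, and B follows from \eqref{cancel}.

\smallskip\noindent\emph{Step 5: the case $\sup_\omega|\Delta_k|\le R_1\dd$.}
Apply Lemma \ref{graze} to $F^k\omega$. We obtain $n\in(k,k+T_0]$ and an interval $\omega'$ on which $c_n$ runs through $[\eta,2\eta]$, while $c_l\ge\eps_0$ for $k<l<n$. On $\omega'$ we have $\lambda_n\asymp\lambda_k/\eta$. The image $F^n\omega'$ has length $\asymp\eta$, so $|\omega'|\asymp\eta^2|\omega|$. Take $\eps=\eta^{3/2}$. For small $\eta$, property A follows from \eqref{small}.

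Suppose that $y\in\EE\cap\omega'$ satisfies \eqref{star}. Along its path put
$$j=c_n\lambda_n=\beta_{n-1}\lambda_{n-1},\qquad Q=\frac{w_n\lambda_n}{j^2}\asymp\frac{w_k}{\eta\lambda_k}.$$
We estimate $\sum_{i\ge k}\partial_yg_i$. By \eqref{gprime}, the terms with $i<n-1$ contribute $O(\eta Q)$, and those with $i>n$ contribute $O(\eta^{1/2}Q)$. Two terms remain.

In $\partial_yg_{n-1}$, everything except the dependence on $\tau_{n-1}$ contributes $O(\eta Q)$. We have
$$\frac{\partial g_{n-1}}{\partial\tau_{n-1}}=\frac{w_{n-1}}{s_{n-1}^2j^2},\qquad|\partial_y\tau_{n-1}|=s_{n-1}\lambda_n(1+O(\eta)),$$
the latter because the flight ends almost tangentially. Hence $|\partial_yg_{n-1}|=Q(1+O(\eta))$.

Next, $g_n=w_nc_n\,j^{-2}(b_n+c_n/\tau_n)^{-1}$. By \eqref{rec}, $\varphi_n'=\K_n+O(\eta)$ and $b_n=2\K_n+O(\eta)$. So $|\partial_yc_n|=\K_n\lambda_n(1+O(\eta))$. The logarithmic derivatives of the other factors are $O(\lambda_n+\eta\lambda_{n+1})=O(\eta^{-1/2}\lambda_n)$. Hence $|\partial_yg_n|=\tfrac12Q(1+O(\eta^{1/2}))$.

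For small $\eta$ the whole sum therefore has modulus at least $Q/4$. By continuity its sign does not depend on $z$. Thus $|\Sigma(y)|\ge\dd/(C\eta)$. If $\eta$ is small in terms of $R_1$, this contradicts \eqref{cancel}, and B follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nc}]
Let $R'$ be given by Lemma \ref{ld} for $\eps=p_0/10$. Let $T$ be large in terms of $R$, $R'$ and $p_0$. For a good $\omega\in\p_k$, consider the cylinders of $\p_{k+T}$ that lie in $\omega'$ and meet the set in Lemma \ref{hole}.A. Cylinders of $\p_{k+T}$ in $\omega$ have length at most $C\Lambda^{-T}|\omega|$. So the chosen ones have total length at least $p_0|\omega|$.

Let $S_k$ be the union of the chosen cylinders over all good $\omega\in\p_k$, and let $G_k$ be the union of the good cylinders of $\p_k$. Then $S_k$ is $\p_{k+T}$-measurable, and
$$\Ex(1_{S_k}\mid\p_k)\ge p_01_{G_k}.$$
Apply Azuma's inequality in each residue class modulo $T$, and use the choice of $R$. Outside a set of measure $Ce^{-\gamma N}$, every $y\in\EE$ belongs to $S_k$ for at least $p_0N/4$ times $k\in[N,2N]$.

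Let $y\in\EE\cap S_k$. By Lemma \ref{known}.A, the inequality in \eqref{star} holds at $y$ for $l\le k+T$. By Lemma \ref{hole}.B there is then $l>k+T$ with $c_l<C\Lambda_0^{-2(l-k)}$. By \eqref{small}, after removing a set of measure $O(\Lambda_0^{-2N})$ we always have $l\le3N$.

For $l\le i\le2l-k$,
$$\Xi_i\ge\Lambda_0^{l-i}\Psi_l\ge C^{-1}\Lambda_0^{l-k}>R'.$$
So at least half of the times in $[k,2l-k]\subset[N,5N]$ have $\Xi_i>R'$. Selecting such intervals from left to right, we cover all $k$ with $y\in S_k$ by disjoint ones. Hence at least $p_0N/8$ times $i\le5N$ have $\Xi_i>R'$. By the choice of $R'$, these $y$ form a set of measure at most $Ce^{-\gamma N}$.
\end{proof}

\section{Fourier decay along unstable fronts}\label{sec_fourier}

\begin{proof}[Proof of Proposition \ref{fourier}]
Write $V_n$ for $V_n^\pm$. Put
$$\sigma=e^{-\eps m},\qquad\ell=\sigma^2,\qquad m=N+K+k .$$
Here $N$ is a large fixed multiple of $\log(1/\sigma)$, the integer $k$ is a large fixed multiple of $N$, and $\eps$ is so small that $K$ exceeds a large multiple of $k$. For small $E_0$ the hypotheses of Proposition \ref{nc} on $N$, $K$ and $w_i$ hold. We show that the integral is $\lesssim\sigma^{1/3}$ whenever $|(\log|h'|)^{(q)}|\le\sigma^{-1}$. The proposition follows with $\gamma_1=\eps/4$.

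\smallskip\noindent\emph{Step 1: bundles and cells.}
The $N$-th image of a piece $\omega$ of order $N$ is a front $W_\omega$, the graph of $\varphi_\omega$ over a grid interval. Group the pieces into \emph{bundles}. Within a bundle the scatterer and the grid interval are the same, and at the left end of that interval the values of $\varphi_\omega$ agree within $\ell^2$ and those of $\varphi_\omega'$ within $\ell$. We need at most $C\ell^{-4}=C\sigma^{-8}$ bundles. Lemma \ref{hol} applies to any two fronts of a bundle.

In each bundle choose a reference front. Its \emph{cells} $\eta$ are its pieces of order $K$, defined with $\sigma/2$ in place of $\sigma$, that lie at distance at least $\sigma^3$ from its ends. Put $p_\eta=|\eta|/\ell$, so that $\sum_\eta p_\eta\le1$.

Carry $\eta$ to $W_\omega$ by the holonomy $H_K^1$, and pull it back to an interval $\omega_\eta\subset\omega$. By the uniqueness in Lemma \ref{cont} these intervals are disjoint. They consist of true, $\sigma/8$-clear orbits, and $|\omega_\eta|\asymp|\omega|p_\eta$. They cover all points that are $\sigma$-clear up to time $m$, except for a set of measure $O(\sigma)$.

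For all $\omega$ in the bundle, $r_{N+K}$ maps $\omega_\eta$ onto the same grid interval $I_\eta$. The corresponding fronts are $O(\theta^K)$-close to the image of $\eta$. Let $V_\eta(r)$ be the value of $V_k$ on that image. By Lemma \ref{typ}.B, at the $\sigma$-typical points of $\omega_\eta$ the function $V_k\circ F^{N+K}$ differs from $V_\eta(r_{N+K})$ by $\lesssim\sigma$.

Let $h_{\omega\eta}$ be $h$ expressed in the coordinate $r\in I_\eta$. By \eqref{cocycle}, \eqref{piece} and Lemma \ref{typ}.A, our integral equals
\begin{equation}\label{cells}
\sum_{\text{bundles}}\ \sum_\eta\frac1\ell\int_{I_\eta}V_\eta(r)\sum_\omega a_{\omega\eta}\,|\omega_\eta|\,e^{\mathrm ih_{\omega\eta}(r)}\,dr
\end{equation}
up to an error $\lesssim\sigma^{1/3}$. Here each $a_{\omega\eta}\lesssim1$ is a constant, equal to $1$ or to $w_{N+K}$. By \eqref{piece}, $|(\log|h_{\omega\eta}'|)'|\le C/\sigma$.

\smallskip\noindent\emph{Step 2: low frequencies.}
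Suppose that $|h_{\omega\eta}'|\le e^{3C_*N}$ somewhere on $I_\eta$. Then $e^{\mathrm ih_{\omega\eta}}$ has variation at most $Ce^{3C_*N}$. By Lemma \ref{equi} and integration by parts, all such terms together contribute $\lesssim\ell^{-1}e^{3C_*N}\theta^k\le\sigma$. We remove them from \eqref{cells}.

\smallskip\noindent\emph{Step 3: orthogonality of high frequencies.}
For two remaining terms $\omega,\omega'$ with the same $\eta$, put
$$\Delta=\log|h_{\omega'\eta}'|-\log|h_{\omega\eta}'|,\qquad\psi=h_{\omega\eta}-h_{\omega'\eta}.$$
Let $\xi\ge e^{3C_*N}$ be the maximum of $|h_{\omega\eta}'|$ and $|h_{\omega'\eta}'|$ on $I_\eta$. Cut $I_\eta$ into intervals of length $\asymp\ell e^{-C_*N}$. On each of them $\Delta$ varies by $O(\sigma e^{-C_*N})$. So on each of them either $|\Delta|\le e^{-C_*N}$ throughout, or
$$|\psi'|\ge\xi e^{-C_*N}/C,\qquad|\psi''|\le C\xi/\sigma$$
throughout. Integrating by parts in the second case, we obtain
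\begin{equation}\label{orth}
\frac1\ell\Big|\int_{I_\eta}e^{\mathrm i\psi}dr\Big|\le\frac1\ell\big|\{r\in I_\eta:|\Delta|\le e^{-C_*N}\}\big|+\sigma^{10}.
\end{equation}

In the coordinate of $W_\omega$, the function $\Delta$ is the function $\Delta_K$ of \eqref{Delta} for the fronts $W_\omega$ and $W_{\omega'}$. Here $f_0$ and $f_1$ are the logarithms of the moduli of the derivatives of $h$ in the coordinate $r_N$, on $\omega$ and on $\omega'$. They do not depend on $\eta$. By \eqref{piece} their first two derivatives are bounded by $\sigma^{-3}$.

By Proposition \ref{nc}, the sum over $\eta$ of $p_\eta$ times the right side of \eqref{orth} is therefore at most
$$\eps_{\omega\omega'}=C\sigma^{10}+C\ell^{-1}\big|\{|\varphi_\omega-\varphi_{\omega'}|<\sigma^{10}\}\big| .$$
Apply the Cauchy--Schwarz inequality in \eqref{cells}, first in $r$, and then in the bundles and cells with the weights $p_\eta$. We find that \eqref{cells} is
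\begin{equation}\label{CS}
\lesssim\sigma^{-4}\Big(\sum_{\text{bundles}}\ \sum_{\omega,\omega'}|\omega|\,|\omega'|\,\eps_{\omega\omega'}\Big)^{1/2}.
\end{equation}

\smallskip\noindent\emph{Step 4: most fronts are distinct.}
Fix $\omega$. Let $0\le\chi\le1$ have Lipschitz norm $O(\sigma^{-10})$, satisfy $\int\chi\,d\mu\le C\sigma^{10}$, and be equal to $1$ on the $\sigma^{10}$-neighbourhood of $W_\omega$. By \eqref{piece}, Lemma \ref{known}.C and \eqref{decay},
\begin{align*}
\sum_{\omega'}\frac{|\omega'|}\ell\big|\{|\varphi_\omega-\varphi_{\omega'}|<\sigma^{10}\}\big|&\le C\int_I\chi\circ F^N\,dy\\
&\le C\int\chi\circ F^N\,d\mu+C\sigma^{-10}\theta^N\lesssim\sigma^{10}.
\end{align*}
So \eqref{CS} is $\lesssim\sigma$.
\end{proof}

\section{Estimates for the Wild part}\label{sec_wild}

Let $(y,t)\in\G\times\mathcal I$. Use Lemma \ref{cont} to continue the forward orbit of $y$ as $t$ varies, keeping its initial point on $\G$ and keeping $r_k$ fixed. This gives a curve $y^+(t')$ with bounded second derivative. Let $a^+(y,t)$ be its velocity at $t$. Define $y^-$ and $a^-$ in the same way, from the first $j$ collisions of $\iota y$. The functions $a^\pm$ are local at the tangency.

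\begin{lemma}\label{speed}
We have $|J|\le C|a^+-a^-|$.
\end{lemma}
\begin{proof}
At a parameter $t'$ near $t$, join the backward orbit of $y^-(t')$ to the forward orbit of $y^+(t')$ by a single flight. Put $\eps=|y^+(t')-y^-(t')|$. The resulting sequence has the prescribed ends. It satisfies the law of reflection, except for an error $O(\eps)$ at the two collisions next to the tangency, and its value of $\delta$ is $O(\eps)$.

Since $\MM^{-1}$ is bounded, the formal orbit with these ends is $O(\eps)$-close to it. So that orbit also has $\delta=O(\eps)$. Divide by $|t'-t|$ and let $t'\to t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{wild}]
For a small $\eps>0$ put
$$p=\lfloor\eps n\rfloor,\qquad m=\lfloor\eps^2n\rfloor,\qquad\sigma=e^{-\gamma_1m/4}.$$
Call $(y,t)$ \emph{typical} if $y$ is $\sigma$-typical up to time $k$ and $\iota y$ is $\sigma$-typical up to time $j$. The other points have area $\lesssim\sigma^{1/3}$. We show that $\int_{\mathcal I}|\mathcal W_{j,k}|\,dt\lesssim\sigma^{1/3}$.

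\smallskip\noindent\emph{Step 1: adapted squares.}
Put $k'=\max\{k-m,0\}$ and $j'=\max\{j-m,0\}$, and let
$$\lambda(y,t)=\max\{\lambda_{k'}(y),\lambda_{j'}(\iota y)\}\ge\Lambda^{n/3}.$$
Consider the dyadic squares of the $(y,t)$-plane that contain a typical point $P$ and have side $\rho\le\sigma^2/\lambda(P)$. The maximal ones are disjoint, cover the typical points, and satisfy $\rho\asymp\sigma^2/\lambda(P)$. Fix one of them, $S$, with base $I$, together with its point $P$.

Apply Lemma \ref{cont} to the forward orbit of $P$ up to time $k'$. Changing $r_{k'}$ by $O(\sigma^2)$ and $t$ by $O(\rho)$ changes $\log\lambda_{k'}$ by $O(\sigma+n\rho/\sigma)$. The initial points obtained in this way therefore cover $S$. So throughout $S$ the orbits up to time $k'$ have one itinerary, are $\sigma/2$-clear, and have comparable $\lambda_{k'}$. The same holds backwards up to time $j'$.

By Lemma \ref{typ}.B and $\rho\le\Lambda^{-n/3}$, the first $\min\{p,k\}$ forward collisions and the first $\min\{p,j\}$ backward collisions vary by at most $\theta^p$ on $S$, if $\eps$ is small. By locality and \eqref{holder}, the functions $J$ and $a^\pm$ differ on $S$ by $O(\theta^p)$ from their values $J_P$ and $a_P^\pm$ at $P$.

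\smallskip\noindent\emph{Step 2: each factor moves by translation.}
Cut $S$ into strips $I\times I'$ with $|I'|=\sigma\rho$, and fix $t_*\in I'$. Let $G^+(y)$ and $G^-(y)$ be $V_k^+(y)$ and $V_j^-(\iota y)$ at the parameter $t_*$, restricted to $I$ and extended by zero. Let $(y,t)$ be a typical point of the strip at distance at least $C\sigma\rho$ from the ends of $I$. We claim that
\begin{equation}\label{transl}
V_k^+(y,t)-G^+\big(y-a_P^+(t-t_*)\big)\lesssim\sigma .
\end{equation}

Continue the orbit from $t$ to $t_*$ with $r_k$ fixed. It moves by $O(\rho)$, and its initial point arrives within $C\rho\theta^p$ of $y-a_P^+(t-t_*)$. By typicality,
$$\rho\lambda_k\le\rho\lambda_{k'}(e^m/\sigma)^C\le(e^m/\sigma)^C .$$
So a displacement of $C\rho\theta^p$ in the initial point is achieved by changing $r_k$ by at most $C\theta^p(e^m/\sigma)^C\le\sigma^2$. The two orbits in \eqref{transl} thus have the same itinerary and are $O(\sigma^2)$-close. With \eqref{holder} this proves the claim. The same argument applies to $V_j^-$, $G^-$ and $a_P^-$.

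Put $a=a_P^+-a_P^-$ and
$$\Omega(x)=\int G^-(y)\,G^+(y-x)\,dy .$$
We have shown that
\begin{equation}\label{strip}
\int_{I'}\Big|\int_IJ\,V_j^-V_k^+\,dy\Big|\,dt\le|J_P|\int_{I'}|\Omega(a(t-t_*))|\,dt+\text{error},
\end{equation}
where the error is $\lesssim\sigma|I||I'|$ plus the area of the non-typical points of the strip.

\smallskip\noindent\emph{Step 3: the convolution is small.}
Suppose that $\lambda(P)=\lambda_{k'}$; the other case is symmetric. Then $k=k'+m$. At the parameter $t_*$, the image $F^{k'}I$ is an unstable front of length $\asymp\sigma^2$. The inverse $h$ of $r_{k'}$ satisfies $|h'|\asymp\rho\sigma^{-2}$. By Lemma \ref{dist}, the first two derivatives of $\log|h'|$ are $O(\sigma^{-2})$, and $|h'|$ has variation $O(\rho\sigma^{-2})$.

Apply Proposition \ref{fourier} with the phase $\xi h$, and use \eqref{cocycle}. Since $e^{-\gamma_1m}=\sigma^4$,
$$\sup_{\xi\neq0}\Big|\int G^+(y)\,e^{\mathrm i\xi y}dy\Big|\lesssim\rho\sigma^2 .$$
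By Plancherel's theorem, $\|\Omega\|_{L^2}\lesssim\rho^{3/2}\sigma^2$.

If $a=0$, then $J_P=0$ by Lemma \ref{speed}. Otherwise that lemma and the Cauchy--Schwarz inequality bound the main term in \eqref{strip} by
$$C|a|\cdot|I'|^{1/2}|a|^{-1/2}\|\Omega\|_{L^2}\lesssim\sigma\,|I|\,|I'| .$$
Summing over all strips and squares completes the proof.
\end{proof}

\section{Estimates for the Tame part}\label{sec_tame}

In this section $t$ is fixed and $\sigma=e^{-\eps n}$, with $\eps$ small. We use that $\iota\circ F^n$ is an involution which reverses orbit segments and has Jacobian $w_n$.

\begin{proof}[Proof of Lemma \ref{equi}]
For $V_n^+$ this is Lemma \ref{known}.C. For $V_n^-$, first discard the part of the front where $c_0<2\sigma$. It has measure $O(\sigma)$, since the front is unstable. Let $W^z$ be the graph of $\varphi+z\sigma^4$.

By Lemma \ref{hol}, $H_n^z$ matches the clear points of $W^0$ and $W^z$, with derivative $1+O(n\sigma)$, and it changes $V_n^-$ by $\lesssim\sigma$. By Lemma \ref{typ}.A, the integrals of $V_n^-$ over $W^0$ and $W^z$ therefore differ by $\lesssim\sigma^{1/3}$.

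Average over $z$ and smooth the resulting density. Up to an error $\lesssim\sigma^{1/3}$, our integral equals $\int\chi V_n^-d\mu$ for a function $\chi$ of Lipschitz norm at most $\sigma^{-C}$. Changing variables by $\iota\circ F^n$, and using \eqref{decay} and \eqref{mean},
$$\int\chi V_n^-\,d\mu=\int A\cdot\chi\circ\iota\circ F^n\,d\mu=O(\sigma^{-C}\theta^n).$$
This is exponentially small if $\eps$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tame}]
We have
$$\mathcal T_n=\int\big((ZA)V_n^++A\,ZB_n+AV_n^+\,Z\log\varrho\big)\,d\mu .$$
Here $ZA$ is local at $0$ and $ZB_n$ is local at $n$. Expand the last term by \eqref{div}. In the term $A\,ZB_n$, and in the terms with $i>n/2$, change variables by $\iota\circ F^n$. This turns $A\,d\mu$ into $V_n^-\,d\mu$ and reverses time. Thus $\mathcal T_n$ is a sum of $O(n)$ integrals
$$\int\frac{G}{c_i}\,V_n^\pm\,d\mu,$$
where $i\le n/2$ and $G$ is a product of at most two functions local at $0$ or at $i$.

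Foliate $M$ by the fronts $\phi=\mathrm{const}$. On those with $c_0\ge\sigma$, take the pieces of order $k=\lfloor3n/4\rfloor$ with mesh $\ell=\sigma^3$. The points left over have measure $\lesssim\sigma^{1/3}$. By H\"older's inequality they contribute $\lesssim\sigma^{1/9}$.

On a piece $\omega$ we have $|G/c_i|\le C/\sigma$. By locality, $G/c_i$ is constant there up to an error $O(\sigma^{-2}(\ell+\theta^{n/5}))=O(\sigma)$. Change variables to $r_k$, and use \eqref{piece}, \eqref{cocycle} and Lemma \ref{equi}. We get
$$\int_\omega\frac G{c_i}\,V_n^\pm\,dy\lesssim|\omega|\big(\sigma+\sigma^{-4}\theta^{n/4}\big).$$
For small $\eps$, summing over the pieces and integrating in $\phi$ gives $\mathcal T_n\lesssim\sigma^{1/9}$.
\end{proof}

\end{document}
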